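# Least-volume hyperbolic 3-manifolds with cusps and geodesic boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal M_{g,k}$ be the Frigerio–Martelli–Petronio class of 3-manifolds of minimal complexity with $k$ cusps and geodesic boundary of genus $g$. We prove that whenever $\mathcal M_{g,k}$ is nonempty, it is exactly the set of least-volume hyperbolic manifolds with that genus and number of cusps. This extends the theorems of Kojima–Miyamoto and Miyamoto to cusped manifolds, and it leads to a complete answer to a question of Ekanayake, Forester and Miller. We also prove that an orientable hyperbolic 3-manifold with $n\ge5$ cusps has volume greater than $1.84\,n$, improving Adams' bound of about $1.015\,n$.

## 1. Introduction

Unless stated otherwise, hyperbolic 3-manifolds are connected, orientable, complete and of finite volume. Boundaries are totally geodesic, and "cusp" means torus cusp. We write $v_3=1.0149\ldots$ and $v_8=3.6638\ldots$ for the volumes of the regular ideal tetrahedron and octahedron.

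Frigerio, Martelli and Petronio [FMP] showed that an ideal triangulation of a manifold with $k$ cusps and closed boundary of genus $g\ge2$ has at least $g+k$ tetrahedra. The class $\mathcal M_{g,k}$ of manifolds attaining this bound is nonempty exactly when $g>k$, or $g=k$ is even. Its members are hyperbolic and all have the same volume $V_{g,k}$.

Ekanayake, Forester and Miller [EFM] classified $\mathcal M_{k,k}$ and $\mathcal M_{k+1,k}$. They observed that least volume and least complexity coincide in the known examples, and they asked whether these two families minimize volume [EFM, Question 1.8].

### Previous results

The members of $\mathcal M_{g,k}$ were known to minimize volume for their genus and number of cusps in these cases:

- $(g,k)=(2,0)$, by Kojima and Miyamoto [KM];
- $k=0$ and all $g$, by Miyamoto [Mi];
- $(g,k)=(2,1)$, by Ekanayake's thesis, as reported in [EFM].

Miyamoto also proved the general inequality $\operatorname{vol}M\ge\frac{v_8}{4\pi}\operatorname{Area}\partial M$, which takes no account of cusps. Nigmedyanov [N] recently found the asymptotics of $V_{g,k}$.

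For manifolds without boundary, the least volume with $n\geq 1$ cusps is known for $n=1,2,4$ [CM, Ag1, Y]. For general $n$, the best linear lower bound I know of is Adams' $nv_3$ [Ad].

### New results

Formula (3.2) below defines $V_{g,k}$ for all $g\ge\max(2,k)$.

**Theorem A.** *Let $M$ be a hyperbolic 3-manifold with $k$ cusps and nonempty compact boundary. Put $g=1-\chi(\partial M)/2$, which is the genus of $\partial M$ if $\partial M$ is connected. If $g\ge k$, then*
$$\operatorname{vol}M\ \ge\ V_{g,k},$$
*with equality if and only if $M\in\mathcal M_{g,k}$.*

So whenever $\mathcal M_{g,k}\neq\emptyset$, least volume is equivalent to least complexity. The question in [EFM] does not fix the genus. In that form it has the following answer.

**Corollary B.** *Consider hyperbolic 3-manifolds with $k$ cusps and nonempty compact connected boundary of any genus.*

1. *For $k\le2$, those of least volume are exactly the members of $\mathcal M_{2,k}$. In particular, the single member of $\mathcal M_{2,2}$, of volume $9.1344\ldots$, is the unique minimizer with two cusps.*
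2. *For $k\ge3$, no member of any $\mathcal M_{g,k}$ has least volume.*

We also add an optimal cusp term to Miyamoto's inequality.

**Theorem C.** *If $M$ has $k$ cusps and nonempty boundary, compact or not, then*
$$\operatorname{vol}M\ \ge\ \frac{v_8}{4\pi}\operatorname{Area}\partial M+(5v_3-v_8)\,k .$$
*Neither constant can be increased.*

Each cusp thus costs $5v_3-v_8=1.4108\ldots$, however far it is from the boundary. This is more than Adams' bound provides, so the proof needs a new estimate on cusp sizes. That estimate also applies to manifolds without boundary.

**Theorem D.** *A hyperbolic 3-manifold $M$ without boundary and with $n\ge5$ cusps has disjoint embedded open horoball neighbourhoods of its cusps, each of volume $\pi/2$. Hence*
$$\operatorname{vol}M\ \ge\ \frac{\pi v_3}{\sqrt3}\,n\ >\ 1.84\,n .$$

The constant cannot exceed $2v_3=2.029\ldots$, since the minimally twisted five-chain link has volume $10v_3$. I do not claim that Theorem D is sharp. Nor do I identify the minimizers for pairs $(g,k)$ with $\mathcal M_{g,k}=\emptyset$.

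### Method

We cut $M$ into Voronoi cells and estimate them piece by piece, following Rogers [R], Böröczky [B] and Miyamoto [Mi]. Here horoballs and boundary planes occur in a single weighted decomposition. The estimate becomes sharp after we move volume between adjacent faces and set aside a term for the shortest return path.

The cusp estimate adapts the paradoxical decomposition of Culler and Shalen [CS]. Agol [Ag2, Lemma 3.1] proved an analogue for $\mathbb Z^2*\mathbb Z$ and suggested that a direct argument of this kind should exist.

No computer calculation is needed.

## 2. Two cusps

**Proposition 2.1.** *Let $\Lambda_1,\Lambda_2\cong\mathbb Z^2$ be the stabilizers of two distinct parabolic fixed points of a torsion-free Kleinian group. Suppose the limit set of $H=\langle\Lambda_1,\Lambda_2\rangle$ has measure zero. Let $B_i$ be the open $\Lambda_i$-invariant horoball with $\operatorname{Area}(\partial B_i/\Lambda_i)=\pi$. Then $B_1\cap B_2=\emptyset$.*

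*Proof.* We first show that $H=\Lambda_1*\Lambda_2$. The groups $\Lambda_i$ determine $j\in\{1,2\}$ cusps of $\mathbb H^3/H$. Choose an aspherical compact core $N$ having the corresponding $j$ tori among its boundary components [Mc]. These tori generate $H_1(N)$, so $b_1(N)\le2j$.

Since $H$ is nonelementary and has infinite covolume, $\partial N$ also has a component of genus at least two. The total genus of $\partial N$ is at most $b_1(N)$, so $j+2\le b_1(N)\le 2j$. Hence $j=2$, $b_1(N)=4$, and $\partial N$ consists of the two tori and one surface of genus two. It follows that $\chi(N)=-1$ and $b_2(N)=2$. The two tori are independent in $H_2(N;\mathbb Q)$, because there is a third boundary component.

Thus $\Lambda_1*\Lambda_2\to H$ is an isomorphism on rational $H_1$ and is onto on rational $H_2$. By Stallings' theorem [S], its kernel lies in every term of the rational lower central series. The group $\mathbb Z^2*\mathbb Z^2$ is residually torsion-free nilpotent [DK], so the kernel is trivial.

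Now let $\Phi$ be a measurable fundamental set for $H$ on its domain of discontinuity $\Omega$. Let $D_i$ be the union of the sets $h\Phi$ over all $h$ whose reduced word does not begin with a letter of $\Lambda_i$. Then $D_i$ is a fundamental set for $\Lambda_i$ on $\Omega$, and $D_1\cup D_2=\Omega$ has full measure.

Normalize so that $B_1=\{t>1\}$ in upper half-space and $\Lambda_2$ fixes $0$. Then $D_1$ has Euclidean area $\pi$. The map $z\mapsto1/z$ conjugates $\Lambda_2$ to a lattice of covolume
$$A=\int_{D_2}|z|^{-4}\ \ge\int_{\mathbb C\setminus D_1}|z|^{-4}\ \ge\int_{|z|>1}|z|^{-4}=\pi .$$
The second inequality holds because $D_1$ has the same area as the unit disc. The Euclidean diameter of $B_2$ is $\sqrt{\pi/A}\le1$, so $B_2$ misses $B_1$. ∎

**Proof of Theorem D.** Let $H$ be generated by the stabilizers of two distinct parabolic points of $\pi_1M$. Then $b_1(H)\le4$, whereas a finite-index subgroup has $b_1\ge b_1(M)\ge n\ge5$. So $H$ has infinite index.

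By tameness [Ag3, CG] and Canary's covering theorem [C], $H$ is geometrically finite or a virtual fibre group. It contains $\mathbb Z^2$, so it is geometrically finite. Its limit set therefore has measure zero [Ah], and Proposition 2.1 gives the required neighbourhoods.

Disjoint cusp neighbourhoods occupy at most the fraction $\sqrt3/(2v_3)$ of the volume [B, Me]. This gives the bound. ∎

## 3. The main inequality

Fix $\ell>0$ and put $C=\cosh\ell$. We use two model tetrahedra.

- $T_\ell$ is the regular truncated tetrahedron with internal edges of length $\ell$. Its dihedral angle is $\alpha$.
- $S_\ell$ has one ideal vertex, with dihedral angles $\pi/3$ there, and three truncated vertices. Its three compact internal edges have length $\ell$ and dihedral angle $\beta$.

Hyperbolic trigonometry gives
$$\cos\alpha=\frac{C}{2C-1},\qquad\cos^2\beta=\frac{C+1}{2(2C-1)} .$$
Both angles increase from $0$ to $\pi/3$ with $\ell$, and $\beta<\alpha$. As $\ell\to0$, the volumes of $T_\ell$ and $S_\ell$ tend to $v_8$ and $\frac52v_3$ (see [N, §4]). Define
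$$P=\operatorname{vol}T_\ell+3\ell\alpha,\qquad Q=2\operatorname{vol}S_\ell+3\ell\beta,$$
$$a=\frac P{4\pi},\qquad b=2a-\frac\ell2,\qquad c=Q-P .$$
Schläfli's formula gives $P'=3\alpha$ and $Q'=3\beta$. Hence $c$ is decreasing, and
$$c\le5v_3-v_8<\pi/2. \tag{3.1}$$

For $g\ge\max(2,k)$ put $F_{g,k}(\ell)=(g-k)P+kQ-\pi\ell$. This function is strictly convex. Its minimum occurs where $6(g-k)\alpha+6k\beta=2\pi$, and its value there is $(g-k)\operatorname{vol}T_\ell+2k\operatorname{vol}S_\ell$. By [FMP, §2], every member of $\mathcal M_{g,k}$ is built from $g-k$ copies of $T_\ell$ and $2k$ copies of $S_\ell$ for exactly this $\ell$. So
$$V_{g,k}=\min_{\ell>0}F_{g,k}(\ell). \tag{3.2}$$

A *return path* is an unoriented geodesic arc perpendicular to $\partial M$ at both ends.

**Theorem 3.1.** *We have $b>0$. Let $M$ have $k$ cusps and nonempty compact boundary. Suppose every return path has length at least $\ell$, and exactly $N$ of them have length $\ell$. Then*
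$$\operatorname{vol}M\ \ge\ a\operatorname{Area}\partial M+2\pi bN+ck. \tag{3.3}$$
*If equality holds, then $M$ has an ideal triangulation with $N+k$ edges, of which exactly $N$ have both ends on $\partial M$, and in which every tetrahedron has at least three vertices on $\partial M$.*

**Proof of Theorem A from Theorem 3.1.** Let $\ell$ be the length of a shortest return path, so that $N\ge1$. Since $\operatorname{Area}\partial M=4\pi(g-1)$, inequality (3.3) reads
$$\operatorname{vol}M\ge F_{g,k}(\ell)+2\pi b(N-1)\ge V_{g,k}.$$

Suppose $\operatorname{vol}M=V_{g,k}$. Then $N=1$ and equality holds in (3.3). The resulting triangulation has $(k+1)-\chi(M)=g+k$ tetrahedra.

Let $e$ be its only edge with both ends on $\partial M$. Some triangle has all three sides equal to $e$, so $e$ cannot join two different components. Every vertex of a tetrahedron that lies on $\partial M$ is an end of $e$. Thus $\partial M$ is connected, and $M\in\mathcal M_{g,k}$. The converse is (3.2). ∎

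Sections 4–7 prove Theorem 3.1. We will use the constants
$$W_0=\frac2{C-1},\quad W_1=\frac3{2C-1},\quad W=\frac4{3C-1},\quad \varepsilon=\sqrt{\frac{C+1}{3(3C-1)}},\quad r=\frac W{1+\varepsilon},$$
$$y_1=\sqrt{W_1-W},\qquad y_2=r\sqrt{(C+1)/6},\qquad W_*=2r+r^2 .$$
Here $\frac13<\varepsilon\le\frac1{\sqrt3}$. Substitution gives
$$1+W=9\varepsilon^2,\quad \frac W{W_1}=1-\varepsilon^2,\quad \frac W{W_0}=1-3\varepsilon^2,\quad y_1^2=\frac{W\varepsilon^2}{1-\varepsilon^2},\quad y_2^2=\frac{2W\varepsilon^2}{(1+\varepsilon)^2}, \tag{3.4}$$
$$2r-\frac{r^2}{W_1}=W,\qquad 2r-\frac{r^2}{W_0}=W+y_2^2,\qquad W_*=W+4y_2^2. \tag{3.5}$$
In particular $y_2<y_1$ and $r<W<W_1<W_0$, and both $W_1$ and $W_*$ are less than $4W$.

## 4. A weighted Voronoi decomposition

Use the hyperboloid model, with form $(\cdot,\cdot)$ of signature $(+,-,-,-)$. Write $M=\widetilde M/\Gamma$, where $\widetilde M\subset\mathbb H^3$ is convex and bounded by disjoint planes. The group $\Gamma$ is geometrically finite of infinite covolume. Its limit set has measure zero [Ah], so Proposition 2.1 applies to every pair of cusp points.

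### Sites

To each boundary plane assign a *plane site* $n$. This is the vector with $(n,n)=-1$ such that, for $p\in\widetilde M$, the number $(p,n)$ is the hyperbolic sine of the distance from $p$ to the plane.

To each cusp point assign, equivariantly, a null vector $v$, called a *cusp site*. Choosing $v$ amounts to choosing the scale of upper half-space coordinates $(z,t)$ in which the cusp is at $\infty$ and $(p,v)=1/t$. In these coordinates the plane with site $n$ is a hemisphere of radius $1/(n,v)$. Choose the largest scale such that

1. all these hemispheres have radius at most $r$, and
2. the cusp lattice has covolume $A_v\le\pi W$.

Call the cusp *tight* if some hemisphere has radius $r$. Otherwise call it *loose*; in that case $A_v=\pi W$.

The horoballs $\{(p,v)<W^{-1/2}\}$ have quotient boundary area at most $\pi$, so they are disjoint by Proposition 2.1. Distinct sites therefore satisfy
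$$(n,n')\ge C,\qquad(n,v)\ge1/r,\qquad(v,v')\ge2/W. \tag{4.1}$$
The last inequality is strict if $A_v<\pi W$. All three lower bounds exceed $1/W$.

### Faces

Let $f(p)=\min_u(p,u)$, the minimum being over all sites. The *cell* of $u$ is the set of $p\in\widetilde M$ with $(p,u)=f(p)$. The cells form a locally finite family of convex polyhedra. Let $X$ be the set of points lying in at least two cells.

Represent $p\in X$ by $Y=p/f(p)$, and call $w=(Y,Y)=f(p)^{-2}$ its *level*. The *sites at* $Y$ are those with $(Y,u)=1$.

Any three sites at $Y$ are linearly independent. Otherwise one of them, $u$, would be a convex combination of the other two, and (4.1) would give $(u,u)>0$.

For two sites $u,u'$, the equations $(Y,u)=(Y,u')=1$ define an affine plane on which $-(\cdot,\cdot)$ is a Euclidean metric. Its *centre* is its unique point of the form $Y_0=\lambda u+\lambda'u'$. One finds $\lambda,\lambda'>0$. Writing $Y=Y_0+z$, we have
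$$w=w_0-|z|^2,\qquad w_0=\lambda+\lambda'.$$
The central level $w_0$ is given by the following table.

| Sites | Central level $w_0$ |
|---|---|
| two planes at distance $\ell'$ | $2/(\cosh\ell'-1)\le W_0$ |
| a cusp and a hemisphere of radius $r'$ | $2r'+r'^2\le W_*$ |
| two cusps | $2/(v,v')\le W$ |

When $u$ is a cusp site, $w=t^2$, and $z$ is the horizontal coordinate in upper half-space.

A *face* is a two-dimensional intersection of two cells. Lengths, angles and areas on faces refer to the Euclidean metric above. A face is *plane* if both its sites are plane sites, and *mixed* if exactly one is. A plane face is *short* if $w_0=W_0$. An element of $\Gamma$ that preserves a face fixes its centre, so $\Gamma$ permutes the faces freely.

**Lemma 4.1.** *Let $Y$ be future timelike, let $w=(Y,Y)$, and suppose $(Y,u)=1$ for the distinct sites listed.*

- **(a)** *For two cusp sites, or four plane sites, or three plane sites and a cusp site, $w\le W$.*
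- **(b)** *For three plane sites, $w\le W+y_1^2$. For two plane sites and a cusp site, $w\le W+y_2^2$.*
- **(c)** *In either case of (b), suppose $w>W$, and let $w_0$ be the central level of two of the plane sites. Then $w_0>W_1$ and $w-W\le\frac49(w_0-w)$.*

*Proof.* We use the reverse Cauchy–Schwarz inequality $w\,(Z,Z)\le(Y,Z)^2$.

The average $q$ of two, three or four plane sites has $(q,q)$ at least $1/W_0$, $1/W_1$ or $1/W$ respectively. The average of two cusp sites has $(q,q)\ge1/W$. Taking $Z=q$ settles the cases with only one kind of site.

Next let $q$ be an average of plane sites with $(q,q)\ge\kappa$, where $0\le\kappa\le1/W$. For a cusp site $v$, take $Z=q+(1-\kappa r)v$. For a further plane site $n$, take $Z=q+\frac{C-\kappa}{C+1}n$. By (4.1) these choices give, respectively,
$$w\le2r-\kappa r^2,\qquad w\le\frac{2C+1-\kappa}{C^2+\kappa}.$$
The first bound and (3.5) finish (a) and (b).

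For (c), take $\kappa=1/w_0$ and write either bound as $w\le\Psi(w_0)$. In both cases $\Psi$ is increasing and concave, and $\Psi(W_1)=W$. Also $\Psi'(W_1)$ equals $(1-\varepsilon)^2$ or $\big(\frac{2C-1}{3C-1}\big)^2$, so it is at most $\frac49$. Hence $w_0>W_1$ and $w-W\le\frac49(w_0-W_1)$. Finally $w\le W_1$ by (b). ∎

### Pieces

Suppose two sites have $w_0>W$. Every other site $u''$ satisfies $(Y_0,u'')>w_0/W>1$. So the two sites span a face, and its centre lies in its interior. In particular there are exactly $N$ orbits of short faces.

By Lemma 4.1(a), such a face has no corner in the open disc $\{w>W\}$. It therefore meets this disc in the complement of finitely many disjoint caps, cut off by *chords*. No cap contains the centre.

Each chord belongs to exactly three faces. Its length $2y$ is the same in all three, because its midpoint has level $W+y^2$. There are two kinds of chord:

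- a *plane chord* lies on three plane faces and has $y\le y_1$;
- a *mixed chord* lies on one plane face and two mixed faces, and has $y\le y_2$.

Join the centre of each face to the ends and midpoints of its chords. This divides $X\cap\{w>W\}$ into *pieces*, which are circular sectors and right triangles. A triangle of *type* $(w_0,y)$ has one leg of length $y$ along a chord. Its other leg has length $x=\sqrt{w_0-W-y^2}$ and ends at the centre. We assign $y=0$ to sectors. The *angle* of a piece is its angle at the centre.

## 5. Mass

Define a signed measure on $X$, called *mass*. A subset of a face receives one contribution from each of the two adjacent cells.

- A cusp cell contributes the volume vertically above the subset.
- A plane cell contributes the volume swept out by the perpendiculars from the subset to the boundary plane, minus $a$ times the area covered by their feet.

By convexity these segments and rays lie in the respective cells. Almost every perpendicular ray from $\partial\widetilde M$ meets $X$, because $\operatorname{vol}M$ is finite. Hence
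$$\operatorname{mass}(X/\Gamma)=\operatorname{vol}M-a\operatorname{Area}\partial M. \tag{5.1}$$

### Densities

Define the following functions of $w>0$:
$$\xi=\sqrt{1+w},\qquad d=\operatorname{arsinh}w^{-1/2},\qquad h=\int_0^d\cosh^2s\,ds=\frac12\Big(d+\frac\xi w\Big),$$
$$\rho=\frac{h-a}{\xi^3},\qquad G=\frac{d-2a}{\xi}.$$
Then $\tanh d=1/\xi$, $\ d'=-1/(2w\xi)$, $\ h'=-\xi/(2w^2)$ and $G'=-\rho$. Write $\xi_0=\xi(w_0)$.

A point $Y=Y_0+z$ on a face of the cell of $n$ lies at distance $d(w)$ from the boundary plane. Its foot is $(Y+n)/\xi$. The distance from this foot to the foot of $Y_0$ has hyperbolic cosine $\xi_0/\xi$. In polar coordinates, the foot map therefore has Jacobian $\xi_0/\xi^3$.

So a plane cell contributes mass with density $\xi_0\rho(w)$. A cusp cell contributes density $1/(2w)$.

The mean of $\xi_0\rho$ over $[w,w_0]$ is
$$E(w,w_0)=\xi_0\,\frac{G(w)-G(w_0)}{w_0-w}=\frac{2\,m(w,w_0)}{\xi\,(\xi+\xi_0)}. \tag{5.2}$$
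Here $m(w,w_0)$ is the mean of $h-a$ over the same interval with respect to the variable $1/\xi$. It is strictly decreasing in both arguments. The mean of the total density is $2E$ on a plane face. On a mixed face it is
$$\widehat E(w,w_0)=E(w,w_0)+\frac1{w_0-w}\int_w^{w_0}\frac{ds}{2s}.$$

For a function $\psi$ of $w$, put
$$\langle\psi\rangle_y=\int_0^1\psi\big(W+(1-\theta^2)y^2\big)\,d\theta .$$
This is the average of $\psi$ along a chord of length $2y$. Integrating over thin wedges from the centre gives
$$\text{mass of a piece}=\text{area}\times\begin{cases}2\langle E(\cdot,w_0)\rangle_y&\text{on a plane face,}\\ \langle\widehat E(\cdot,w_0)\rangle_y&\text{on a mixed face.}\end{cases} \tag{5.3}$$

Let $\Xi=\xi(W_0)$. Since $d(W_0)=\ell/2$, we have $b=-\Xi\,G(W_0)$. A plane triangle of type $(W_0,y)$ has angle $\phi=xy\langle1/(W_0-w)\rangle_y$. By (5.3) its mass is
$$b\phi+yJ(y),\qquad\text{where}\quad J(y)=\Xi\sqrt{W_0-W-y^2}\ \Big\langle\frac{G}{W_0-w}\Big\rangle_y. \tag{5.4}$$
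Finally, put $\sigma=\langle\widehat E(\cdot,W_*)\rangle_{y_2}$.

### The model tetrahedra

**Lemma 5.1.** *We have $J(y_1)=0$ and $c=6\sqrt3\,y_2^2\,\sigma+6y_2J(y_2)$.*

*Proof.* Apply the construction inside each model tetrahedron, using its four vertices as sites. Each lateral face is perpendicular to the truncation planes or horospheres at its three vertices. So the perpendiculars from the dual spine sweep out the tetrahedron.

In $T_\ell$, the edge midpoints, hexagon centres and centre have levels $W_0$, $W_1$ and $W$. The spine consists of twelve plane triangles of type $(W_0,y_1)$, with total angle $6\alpha$. The truncation faces have total area $4\pi-12\alpha$. Thus
$$12y_1J(y_1)=\operatorname{vol}T_\ell-a(4\pi-12\alpha)-6\alpha b=P-4\pi a=0 .$$

Place $S_\ell$ with its ideal vertex at $\infty$ and with truncation hemispheres of radius $r$. Their centres form an equilateral triangle of side $2r\cosh(\ell/2)$, inradius $y_2$ and circumradius $2y_2$. The base of $S_\ell$ lies on a hemisphere of radius $\sqrt{4y_2^2-r^2}=r/\sqrt{W_1}$. The four site functions agree on the axis at height $\sqrt{W_*-4y_2^2}=\sqrt W$. This point is above the base, since $r<W<W_1$.

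The spine of $S_\ell$ therefore consists of

- three plane triangles of type $(W_0,y_1)$ and three of type $(W_0,y_2)$, with total angle $3\beta$;
- six mixed triangles of type $(W_*,y_2)$, each of area $\frac{\sqrt3}2y_2^2$.

The truncation faces have total area $2\pi-6\beta$. So
$$3y_2J(y_2)+3\sqrt3\,y_2^2\sigma=\operatorname{vol}S_\ell-a(2\pi-6\beta)-3\beta b=c/2. \qquad∎$$

Since $J(y_1)=0$, the function $G$ changes sign on $(W,W_1)$. Thus
$$d(W_1)<2a<d(W). \tag{5.5}$$
In particular $b=2a-d(W_0)>0$.

If $w\le4W$, then $\sinh2d(w)\ge2w^{-1/2}\ge\sinh d(W)$, and so $h(w)\ge d(w)>a$. On $(0,4W]$ both $h-a$ and $\xi^{-3}$ are positive, decreasing and convex. Hence
$$\rho\text{ is positive, decreasing and convex on }(0,4W]. \tag{5.6}$$

In particular, mass has positive density on $X\cap\{w\le W\}$. Also, by (5.2), $\widehat E$ is positive and decreasing in both variables for $w<w_0\le W_*$. Therefore
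$$\text{every mixed piece has mass at least }\sigma\times\text{its area, and }\sigma>0. \tag{5.7}$$

## 6. Three estimates

**Lemma 6.1.** *The function $J$ is nonnegative and decreasing on $[0,y_1]$.*

*Proof.* We claim that $G(w)/(W_0-w)$ is decreasing on $[W,W_1]$. Where $G\le0$, this holds because $G$ decreases by (5.6). Where $G\ge0$, write
$$\frac{\Xi\,G(w)}{W_0-w}=E(w,W_0)-\frac b{W_0-w}.$$
Here $E(w,W_0)>0$, so it is decreasing in $w$ by (5.2). The term $-b/(W_0-w)$ is decreasing too. This proves the claim.

The average in (5.4) is thus decreasing in $y$, and it vanishes at $y_1$. The factor in front of it is positive and decreasing. ∎

**Lemma 6.2.** *In a plane face that is not short, every sector has positive mass, and every triangle of type $(w_0,y)$ has mass greater than $yJ(y)$. In a short face, a sector of angle $\phi$ has mass greater than $b\phi$.*

*Proof.* A sector has mass $\phi\,\xi_0(G(W)-G(w_0))$. We have $G(W)>0$, and $G$ is strictly decreasing wherever it is nonnegative. This gives both statements about sectors.

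For a triangle, put $w_1=W+y^2$. Fix $w\in[W,w_1]$ and define
$$K(s)=\frac{\sqrt{(s-w_1)(1+s)}}{s-w},\qquad s\in[w_0,W_0].$$
By (5.3) and (5.4), it suffices to prove
$$K(w_0)\big(G(w)-G(w_0)\big)>K(W_0)\,G(w). \tag{6.1}$$
Lemma 4.1(c) gives $w_0>W_1$. So $G(w_0)<0$ and $G(W_0)<0$, by (5.5).

*Case 1: $G(w)\ge G(w_0)$.* Differentiation shows that $K'(s)\le0$ if and only if
$$\frac{w_1-w}{s-w_1}+\frac{2(w_1-w)}{1+w_1}\le1 .$$
The first term is at most $\frac49$ by Lemma 4.1(c). The second is at most
$$\frac{2(W_1-W)}{1+W_1}=\frac1{3C-1}\le\frac12.$$
Thus $K(w_0)\ge K(W_0)$, and (6.1) follows from $G(w_0)<0$.

*Case 2: $G(w)<G(w_0)$.* Then $m(w,w_0)<0$. By (5.2),
$$K(s)\big(G(w)-G(s)\big)=\frac2{\xi(w)}\cdot\frac{\sqrt{\xi(s)^2-\xi(w_1)^2}}{\xi(w)+\xi(s)}\cdot m(w,s).$$
For $s\ge w_0$, the middle factor is positive and increasing, and the last is negative and decreasing. So the left side of (6.1) is at least $K(W_0)(G(w)-G(W_0))$, which exceeds $K(W_0)G(w)$. ∎

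The next lemma is the only numerical estimate.

**Lemma 6.3.** *We have $c<4\pi y_2^2\,\sigma$ and $c<\pi W\sigma$.*

*Proof.* **Step 1: a lower bound for $a$.** The identity $J(y_1)=0$ says that $2a$ is the mean of $d(W_1-\theta^2y_1^2)$ over $\theta\in[0,1]$ with weight
$$\frac1{\xi(W_1-\theta^2y_1^2)\,(L+\theta^2)},\qquad L=\frac{W_0-W_1}{y_1^2}=\frac{3C-1}{C-1}>3 .$$
The ratio of this weight to $1/(3+\theta^2)$ is increasing in $\theta$. So the weighted mean of $\theta^2$ is at least its mean for the weight $1/(3+\theta^2)$, which is $6\sqrt3/\pi-3>0.3$. Since $d$ is convex and decreasing, Jensen's inequality gives
$$2a\ge d(w^\sharp),\qquad w^\sharp=W+0.7\,y_1^2 .$$

**Step 2: an upper bound for $J(y_2)$.** For $w\ge W$, Step 1 and the formula for $d'$ give
$$G(w)\le\frac{(w^\sharp-w)^+}{2W(1+W)}=\frac{(w^\sharp-w)^+}{18W\varepsilon^2}.$$
By (3.4), $y_1^2\le1.5\,W\varepsilon^2$ and $y_2^2\ge0.8\,W\varepsilon^2$. Convexity of the positive part gives
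$$\big\langle(w^\sharp-w)^+\big\rangle_{y_2}\le\tfrac13(0.7y_1^2)+\tfrac23(0.7y_1^2-y_2^2)^+\le\big(0.35+\tfrac16\big)W\varepsilon^2 .$$
Note that $(0.35+\frac16)/18<0.029$.

Let $x^2=W_0-W-y_2^2$, which equals $(W_0-r)^2/W_0$ by (3.5). Along the chord we have $W_0-w\ge x^2$. Therefore
$$J(y_2)\le0.029\,\frac\Xi x=0.029\,\frac{\cosh(\ell/2)}{1-r/W_0}=0.029\,\frac{\sqrt3\,y_2\,(1+\varepsilon)^2}{W\varepsilon(1+3\varepsilon)} .$$

**Step 3: a lower bound for $\sigma$.** The number $\sigma$ is the mean of $\frac1{2w}+\xi(W_*)\rho(w)$ over a triangle of type $(W_*,y_2)$. This function is convex by (5.6). The mean of $w$ over the triangle is
$$\bar w=W+\tfrac73y_2^2\le1.63\,W\le3.26 .$$
At $w=\bar w$, inequality (5.5) gives
$$2a-d<d(W)-d(\bar w)\le W^{-1/2}-\bar w^{-1/2}\le0.28\,\bar w^{-1/2}\le0.28\,\xi/\bar w .$$
Hence $h-a\ge0.36\,\xi/\bar w$ there. Since $\xi(\bar w)<2.07$ and $\xi(\bar w)\le\xi(W_*)$, Jensen's inequality yields
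$$\sigma\ge\frac1{2\bar w}+\frac{0.36}{2.07\,\bar w}>\frac2{3\bar w}.$$

**Step 4: conclusion.** Combining Steps 2 and 3 with (3.4),
$$\frac{J(y_2)}{\sqrt3\,y_2\,\sigma}\le0.0435\,\frac{1+2\varepsilon+\frac{17}3\varepsilon^2}{\varepsilon(1+3\varepsilon)}\le\frac{0.0435}\varepsilon\Big(2\varepsilon+\frac1{1+3\varepsilon}\Big)<\frac1{15\varepsilon}.$$
The last step holds because the bracket is increasing on $[\frac13,\frac1{\sqrt3}]$ and is less than $1.53$ at the right endpoint. Lemma 5.1 now gives
$$c<6\sqrt3\,y_2^2\,\sigma\Big(1+\frac1{15\varepsilon}\Big).$$

Since $\varepsilon>\frac13$ and $7.2\sqrt3<12.48<4\pi$, the first claim follows. For the second, the right side equals
$$12\sqrt3\,\frac{\varepsilon\,(\varepsilon+1/15)}{(1+\varepsilon)^2}\,W\sigma .$$
The coefficient of $W\sigma$ is increasing in $\varepsilon$, and it is less than $3.11$ at $\varepsilon=1/\sqrt3$. ∎

## 7. Proofs of Theorem 3.1 and Theorem C

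### The inequality

Redistribute mass equivariantly in two steps.

1. From each piece of angle $\phi$ in a short face, set aside $b\phi$. In $X/\Gamma$ this sets aside $2\pi bN$ in total.
2. Each half of a mixed chord lies on one plane triangle and two mixed triangles. Move mass $\frac12yJ(y)$ from the plane triangle to each of the two mixed triangles.

By (5.4) and Lemmas 6.1 and 6.2, every piece of a plane face keeps nonnegative mass. It keeps positive mass if the face is not short. Mixed pieces have positive mass and lose none. The density on $\{w\le W\}$ is positive.

By (5.1), it now suffices to find mass at least $c$ for each cusp, using no mass twice.

*Loose cusps.* Modulo the cusp lattice, the boundary of the cusp cell projects vertically onto a torus of area $\pi W$. The projection preserves area on each face.

Where $w\le W$, the cusp cell's own contribution has density at least $1/(2W)$. The rest consists of mixed pieces, to which (5.7) applies. The total is at least $\min(\pi/2,\ \pi W\sigma)$. This is greater than $c$, by (3.1) and Lemma 6.3.

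*Tight cusps.* Choose one mixed face of the cusp with $w_0=W_*$. Its disc $\{w>W\}$ has radius $2y_2$. We claim that each piece of this face with angle $\phi$ now has mass at least $c\phi/2\pi$.

A sector has mass at least $2y_2^2\sigma\phi$. This is greater than $c\phi/2\pi$, by Lemma 6.3.

A triangle has $y=2y_2\sin\phi\le y_2$, so $\phi\le\pi/6$. Its new mass divided by $\phi$ is
$$y_2^2\,\frac{\sin2\phi}\phi\,\langle\widehat E(\cdot,W_*)\rangle_y+y_2\,\frac{\sin\phi}\phi\,J(y).$$
Every factor is nonnegative and nonincreasing in $\phi$, and the first term is strictly decreasing. At $\phi=\pi/6$ the value is $c/2\pi$, by Lemma 5.1. This proves the claim.

The angles of the pieces sum to $2\pi$, so the chosen face carries mass at least $c$. This proves (3.3).

### Equality

Suppose equality holds. The strict inequalities above imply the following.

- The set $X\cap\{w\le W\}$ has area zero, so $w\ge W$ on all of $X$.
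- Every plane face is short.
- Every cusp is tight and has just one orbit of faces.
- That face consists of twelve triangles of angle $\pi/6$, so $A_v=6\sqrt3y_2^2<\pi W$.

Thus $X/\Gamma$ has $N+k$ faces, each a compact polygon. Also $(v,v')>2/W$ for distinct cusp sites, so no point of $X$ has two cusp sites.

Suppose a point $Y\in X$ has four plane sites, with average $q$. Then equality holds in $w\,(q,q)\le1$, so $Y=Wq$. By (4.1), every other site $u$ has $(Y,u)>1$. Hence no point of $X$ has more than four sites.

Four sites at a point are linearly independent. Otherwise they would be the sites along a whole segment of $X$. On that segment $w=W$ by Lemma 4.1(a), which contradicts $w=w_0-|z|^2$.

So $X/\Gamma$ is a special spine of $M$. Its dual ideal triangulation has one edge for each face, and each tetrahedron has at least three vertices on $\partial M$. This completes the proof of Theorem 3.1. ∎

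### Proof of Theorem C

If $\partial M$ is compact, let $\ell\to0$ in (3.3).

In general, run the same proof with $\ell=0$. The sites are the boundary planes and the torus cusps only. The constants become
$$C=1,\quad W_0=\infty,\quad W_1=3,\quad W=2,\quad a=\frac{v_8}{4\pi},\quad c=5v_3-v_8,$$
and $J(y)=\langle G\rangle_y$. Lemmas 5.1, 6.1 and 6.3 pass to the limit, with weak inequalities. The proofs of Lemmas 4.1 and 6.2 apply with $1/W_0=0$, $K(\infty)=1$ and $G(\infty)=0$, again with weak inequalities. We set aside no mass.

The only new feature is that two boundary planes may be tangent at infinity. Normalize them to be $\operatorname{Re}z=\pm1$. Their bisector has coordinates $(s,t)$, where $z=is$, and its level function is $w=t^2$.

Each other site removes from the bisector at most a half-disc $(s-s_0)^2+t^2<w_1$, and $w_1\le W_1$ by Lemma 4.1(b). As before, there are no corners in $\{w>W\}$. So that part of the face divides into vertical strips, each lying above half a chord or above a segment of $\{w=W\}$.

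On either plane, the foot of $(s,t)$ has height $\xi$, and the area element of the feet is $\xi^{-2}\,ds\,d\xi$. The mass above level $w$, per unit of $s$, is therefore $\int_w^\infty\rho=G(w)$.

A strip above half a chord thus has mass $yJ(y)$, and the other strips have positive mass. These are the only properties of plane pieces used in the redistribution, so the inequality follows.

Finally, (3.2) gives $V_{g,k}\le gv_8+k(5v_3-v_8)$. This exceeds the bound of Theorem C by only $v_8$. Letting $g\to\infty$ with $k=0$, and then with $k=g-1$, shows that neither constant can be increased. ∎

## 8. Proof of Corollary B

**Part 1.** If $k\le2$, then $g\ge k$ automatically. Since $F_{g+1,k}=F_{g,k}+P$, the number $V_{g,k}$ is strictly increasing in $g$. Now apply Theorem A. The class $\mathcal M_{2,2}$ has one member, whose volume is computed in [EFM].

**Part 2.** We close up the chains of [EFM, §3] in a different way.

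Let $\beta_1,\beta_2,\beta_3\in(0,\pi/2)$ have sum less than $\pi$. There is a unique $\lambda\in(0,1)$ for which the angles $\gamma_i=\arccos(\lambda\cos\beta_i)$ sum to $\pi$. Inscribe a triangle $\Delta$ with angles $\gamma_i$ in the unit circle, and label by $i$ the side opposite $\gamma_i$.

Take the region of upper half-space above $\Delta$ and outside the concentric hemisphere of radius $\lambda$. Truncate it by the hemispheres of radius $\sqrt{1-\lambda^2}$ centred at the vertices of $\Delta$. These are disjoint, because $\sin\gamma_i>\sqrt{1-\lambda^2}$. The result is a partially truncated tetrahedron $S(\beta_1,\beta_2,\beta_3)$ with one ideal vertex and base angles $\beta_i$.

Its vertical edges have equal length when measured to a horosphere, and $\sum\gamma_i$ is constant. By Schläfli's formula, its volume is strictly decreasing in each $\beta_i$.

Glue the copies over $\Delta$ and $-\Delta$ along their vertical faces by translations. This gives a *block* with one complete cusp and two free hexagonal faces. It has three compact internal edges, labelled $1,2,3$, with angles $2\beta_i$. A half-turn exchanges the two hexagons and preserves the labels.

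Arrange $k$ blocks in a chain, alternating the block with its mirror image and gluing hexagons by label-preserving isometries. Close the chain as follows.

- **$k\ge4$ even.** Take all $\beta_i=\pi/k$, and close the chain preserving labels.
- **$k\ge3$ odd.** Take $\beta_1=\pi/k$ and $\beta_2=\beta_3=\pi/(2k)$, and close the chain by the isometry exchanging labels $2$ and $3$.

In both cases the gluing is orientable and every edge has total angle $2\pi$. We obtain a hyperbolic manifold with $k$ cusps and compact geodesic boundary. The boundary is connected, because the six truncation triangles of each block share a vertex.

This manifold consists of $2k$ tetrahedra, with all $\beta_i\ge\pi/(2k)$. Every member of $\mathcal M_{g,k}$ contains $2k$ copies of $S(\beta,\beta,\beta)$ with $\beta\le\pi/(3k)$. It therefore has strictly larger volume. ∎
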